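\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lemm}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NR}{N_{\mathbb{R}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ord}{\operatorname{ord}}

\title{Elliptic hypergeometric integrals of arbitrary type and their $q$-difference systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the elliptic hypergeometric integral attached to an arbitrary reductive group and an arbitrary balanced family of weights. We prove that its $q$-difference de Rham cohomology is finite dimensional, which gives an elliptic Wilf--Zeilberger theorem in any number of variables. For non-resonant parameters we compute the dimension, and we prove that integration is a perfect pairing with the cohomology obtained by exchanging the two bases. Hence the integrals give all solutions of the corresponding $q$-difference system, and their determinant factorizes into elliptic gamma functions and theta functions.
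\end{abstract}

\section{Introduction}

Three basic facts about the Gauss hypergeometric function can be read off from Euler's integral
\begin{align}
\int t^{\alpha-1}(1-t)^{\gamma-\alpha-1}(1-xt)^{-\beta}\,dt .
\end{align}
The function satisfies a linear equation, because the de Rham cohomology of the integrand is finite dimensional. The equation has rank two, because that is the dimension. All its solutions are integrals, because the cohomology pairs perfectly with a space of cycles. The same three questions arise for every class of hypergeometric integrals.

Nobukawa \cite{N} answered them for the Jackson integral of Riemann--Papperitz type
\begin{align}\label{RP}
\int\prod_{k=1}^{M+3}\frac{(a_kt;q)_\infty}{(b_kt;q)_\infty}\,d_qt\qquad(a_1\cdots a_{M+3}=q^2b_1\cdots b_{M+3}),
\end{align}
which represents Kajihara's series $W^{M,2}$ and satisfies a system of rank $M+1$. He asked for a derivation of such systems that extends to more general $q$- and elliptic series, and for analogs of the Selberg and GKZ integrals \cite[Section 5, (1) and (4)]{N}. The condition in \eqref{RP} is a limit of an elliptic balancing condition (section \ref{secSL2}). We take up these questions at the elliptic level, for the general integral
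\begin{align}\label{int}
I(a)=\oint\Delta(z),\qquad
\Delta(z)=\frac{\prod_{\mu\in\Sigma}\Gamma(a_\mu z^\mu)}{\prod_{\alpha\in R}\Gamma(z^\alpha)} .
\end{align}
Here $\Gamma$ is the elliptic gamma function with bases $p,q$, the set $R$ is a root system (possibly empty), and $\Sigma$ is a family of weights. The elliptic Dixon and Selberg integrals have this form, and so do the superconformal indices of gauge theories \cite{SV}.

For Jackson integrals there is a general theory. The cohomology was introduced by Aomoto \cite{Ao} and studied by Aomoto--Kato \cite{AK} and Sabbah \cite{Sa}. The existence of recurrences for proper $q$-hypergeometric multisums is a theorem of Wilf and Zeilberger \cite{WZ}. In the elliptic case, systems have been found family by family: in one variable by Spiridonov \cite{Sp}, for integrals of type I by Rains and Spiridonov \cite{Ra,RS}, and for the $BC_n$ Selberg type and a $G_2$ integral by Ito and Noumi \cite{IN1,IN2}. These works use bases or identities special to each family. In physics, a related count of solutions of Bethe equations is due to Closset, Kim and Willett \cite{CKW}. To our knowledge, even the existence of a difference equation for \eqref{int} was not known in general.

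Let $H_p$ be the space of $p$-elliptic multipliers of $\Delta$ with prescribed poles, modulo $q$-differences. Define $H_q$ by exchanging $p$ and $q$. Our main results are the following.
\begin{itemize}
\item $H_p$ is finite dimensional for all balanced parameters (Theorem \ref{finite}). Creative telescoping therefore succeeds, with theta quotients as coefficients (Theorem \ref{wz}).
\item For non-resonant parameters, $(f,g)\mapsto\oint fg\Delta$ is a perfect pairing of $H_p$ with $H_q$ (Theorem \ref{perfect}). The integrals form a fundamental matrix of the $q$-difference system, and its determinant factorizes (Theorem \ref{system}).
\item For non-resonant parameters and any generic vector $\eta$,
\begin{align}\label{cubes}
\dim H_p=\sum_{J}|\det J|^3 ,
\end{align}
where $J$ runs over the bases in $\Sigma$ whose cone contains $\eta$. The dimension of the Weyl invariant part is also given by a finite formula (Theorem \ref{rank}).
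\end{itemize}
The sum \eqref{cubes} with exponent $1$ is the rank of a GKZ system \cite{GKZ}. With exponent $2$ it is the number found by Aomoto and Kato for Jackson integrals.

All three results come from one sheaf on a compact real torus of dimension $3n$, where $n$ is the number of integrations. This torus has two fibrations by abelian varieties. The first identifies the cohomology of the sheaf with $H_p$, and the second relates it to the dual of $H_q$. For $n=1$, such tori appear in Mochizuki's work on triply periodic monopoles and difference modules on elliptic curves \cite{Mo}. Our local computation uses the convexity argument behind the cellular resolutions of \cite{BPS}. The idea of pairing $p$-elliptic with $q$-elliptic functions is taken from \cite{Ra,RS,IN1}.

Section \ref{secpre} defines the contour and the cohomology. Section \ref{seccoh} proves the theorems on cohomology, and section \ref{secsys} derives the difference systems. Section \ref{secex} treats two examples, and section \ref{secsum} lists what remains open.

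\section{Preliminaries}\label{secpre}

Let $0<|p|,|q|<1$, with $q^jp^k\ne1$ for all integers $(j,k)\ne(0,0)$. We put
\begin{gather}
\theta_p(x)=\prod_{k\ge0}(1-p^kx)(1-p^{k+1}/x),\qquad
\Gamma(x)=\prod_{j,k\ge0}\frac{1-q^{j+1}p^{k+1}/x}{1-q^jp^kx},\\
\theta_p(x)_l=\frac{\Gamma(q^lx)}{\Gamma(x)},\qquad
\theta_q(x)_l=\frac{\Gamma(p^lx)}{\Gamma(x)}\qquad(l\in\Z).
\end{gather}
Thus $\theta_p(x)_l=\theta_p(x)\theta_p(qx)\cdots\theta_p(q^{l-1}x)$ for $l\ge0$. Write $[\,\cdot\,]$ for $1$ if the enclosed statement holds and $0$ otherwise. At $x=q^{-j}p^{-k}$ we have
\begin{align}\label{orders}
\begin{gathered}
\ord\Gamma(x)=[j<0]+[k<0]-1,\\
\ord\theta_p(x)_l=[j<l]-[j<0],\qquad
\ord\theta_q(x)_l=[k<l]-[k<0],
\end{gathered}
\end{align}
and there are no other zeros or poles. We also have
\begin{align}\label{cross}
\frac{\Gamma(q^jp^kx)\Gamma(x)}{\Gamma(q^jx)\Gamma(p^kx)}=(-x)^{-jk}q^{-k\binom j2}p^{-j\binom k2}.
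\end{align}

Let $T\cong(\C^\times)^n$ be a maximal torus of a connected complex reductive group $G$. Let $N$ be its cocharacter lattice, $R$ the set of roots and $W$ the Weyl group. For $z\in T$ we have $\log|z|\in\NR=N\otimes\R$. A meromorphic function on $T$ is \emph{$p$-elliptic} if it is invariant under $z\mapsto p^\nu z$ for all $\nu\in N$. We put $X_p=T/p^N$.

Let $\Sigma$ be a finite family of non-zero characters which spans $\NR^*$; repetitions are allowed. Let $a_\mu\in\C^\times$ be parameters such that the family of pairs $(\mu,a_\mu)$ is $W$-invariant. The integrand in \eqref{int} is
\begin{align}
\Delta=\delta_p\,\delta_q\prod_{\mu\in\Sigma}\Gamma(a_\mu z^\mu),\qquad
\delta_p=\prod_{\alpha>0}\theta_p(z^\alpha),\quad\delta_q=\prod_{\alpha>0}\theta_q(z^{-\alpha}).
\end{align}

\begin{defn}
The data are \emph{balanced} if $\sum_{\mu\in\Sigma}\mu^{\otimes3}=0$ and, for all $\nu,\nu'\in N$,
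\begin{align}\label{bal}
\prod_{\mu\in\Sigma}a_\mu^{\mu(\nu)\mu(\nu')}
=(pq)^{\frac12\sum_{\mu\in\Sigma}\mu(\nu)\mu(\nu')-\frac12\sum_{\alpha\in R}\alpha(\nu)\alpha(\nu')}.
\end{align}
A \emph{positive circuit} is a minimal linearly dependent subfamily $C\subset\Sigma$ whose relation $\sum_{\mu\in C}n_\mu\mu=0$ has coprime positive integer coefficients. We put $a_C=\prod_{\mu\in C}a_\mu^{n_\mu}$. The parameter $a$ is \emph{non-resonant} if $a_C\notin q^\Z p^\Z$ for every positive circuit $C$.
\end{defn}

We assume throughout that the data are balanced. The cubic condition makes $\sum_\mu\mu(\nu)\mu(\nu')$ even. Applying \eqref{cross} to the factors $\Gamma(a_\mu z^\mu)$ and $1/\Gamma(z^\alpha)=\Gamma(pqz^{-\alpha})$, we obtain
\begin{align}\label{comm}
\Delta(q^\nu p^{\nu'}z)\Delta(z)=\Delta(q^\nu z)\Delta(p^{\nu'}z).
\end{align}

Put $D_\mu^{j,k}=\{z\mid a_\mu q^jp^kz^\mu=1\}$. We call $\mu$ \emph{active} at $z$ if $z\in D_\mu^{j_\mu,k_\mu}$ for some pair $(j_\mu,k_\mu)$; this pair is then unique. If all members of a positive circuit $C$ are active at $z$, then
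\begin{align}\label{circ}
a_C\,q^{\sum n_\mu j_\mu}p^{\sum n_\mu k_\mu}=1 .
\end{align}
By Gordan's theorem, a family without positive circuits lies in an open half-space. So for non-resonant $a$, the weights active at any point lie in an open half-space.

Next we define the contour. Let $h$ be meromorphic on $T$, with poles in a union $P$ of divisors $D_\mu^{j,k}$ whose indices $j,k$ are bounded below. Such a union is locally finite. Let $S(z)$ be the set of $\mu$ such that a member $D_\mu^{j,k}$ of $P$ passes through $z$. We call $P$ \emph{unpinched} if no $S(z)$ contains a positive circuit. For non-resonant $a$ this always holds.

\begin{defn}
A smooth bounded map $v:T\to\NR$ is \emph{admissible} for $P$ if $\mu(v(z))<\log|z^\mu|$ for all $z$ and all $\mu\in S(z)$. Then $\xi(z)=\log|z|-v(z)$ is a proper map which does not vanish on $P$. Choose an $n$-form $\beta$ on $\NR$ of integral $1$, supported in a ball about $0$ which misses $\xi(P)$. We put
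\begin{align}\label{oint}
\oint h=\frac1{(2\pi\sqrt{-1})^n}\int_T h\,\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_n}{z_n}\wedge\xi^*\beta ,
\end{align}
with the orientation for which $\oint1=1$.
\end{defn}

\begin{lemm}\label{contour}
If $P$ is unpinched, an admissible map exists, and $\oint h$ does not depend on the choices. It is invariant under $q^N$, $p^N$ and $W$, and is holomorphic in the parameters as long as $P$ remains unpinched. If all $|a_\mu|<1$, then $\oint\Delta$ is the integral over the unit torus.
\end{lemm}

\begin{proof}
There is a constant $c$ such that $\log|z^\mu|\ge-c$ whenever $\mu\in S(z)$. For each subfamily $S$ without positive circuits, choose $v_S$ with $\mu(v_S)<-c$ for all $\mu\in S$. We have $S(z')\subset S(z)$ for $z'$ near $z$. So a partition of unity patches the constants $v_{S(z)}$ into an admissible map.

Admissible maps form a convex set, and Stokes' theorem gives independence of the choices. Invariance follows by transporting $v$. For nearby parameters we can keep $v$ on a large compact set and change it only outside, with the same bound. This leaves $\xi^*\beta$ unchanged and proves holomorphy. If all $|a_\mu|<1$, the map $v=0$ is admissible for the poles of $\Delta$.
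\end{proof}

Finally we define the cohomology. For $l=(l_\mu)\in\Z^\Sigma$, let $\cL_l$ be the invertible sheaf on $X_p$ of meromorphic germs $f$ such that
\begin{align}
f\delta_p\Big/\prod_{\mu\in\Sigma}\theta_p(a_\mu z^\mu)_{l_\mu}\quad\text{is holomorphic}.
\end{align}
These sheaves increase as $l$ decreases. The first Chern class of $\cL_l$ is given by the quadratic form
\begin{align}\label{Ql}
Q_l=\sum_{\alpha>0}\alpha^2-\sum_{\mu\in\Sigma}l_\mu\mu^2
\end{align}
on $N$, and $\chi(X_p,\cL_l)=\det Q_l$. If $Q_l$ is positive definite, then $\cL_l$ is ample, so $\cL_l$ has cohomology only in degree $0$ and $\cL_l^{-1}$ only in degree $n$ \cite{BL}.

Put $\cV=\bigcup_l\cL_l$ and $V_p=H^0(X_p,\cV)$. Cohomology on a compact space commutes with direct limits, so $H^i(X_p,\cV)=0$ for $i>0$. By \eqref{orders}, the stalk $\cV_z$ is free of rank one over $\cO_z$, and
\begin{align}\label{stalk}
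\cL_{l,z}=\cV_z\prod_{\mu\text{ active},\ l_\mu>j_\mu}x_\mu,\qquad x_\mu=1-a_\mu q^{j_\mu}p^{k_\mu}z^\mu .
\end{align}
For $\nu\in N$ put
\begin{align}
(\tau_\nu f)(z)=f(q^\nu z)\,\Delta(q^\nu z)/\Delta(z).
\end{align}
By \eqref{comm}, $\tau_\nu$ preserves $p$-ellipticity. A germ $f$ lies in $\cL_l$ exactly when $f\Delta$ is a holomorphic multiple of $\delta_q\prod_\mu\Gamma(a_\mu q^{l_\mu}z^\mu)$. Hence $\tau_\nu$ carries $\cL_l$ to $\cL_{(l_\mu+\mu(\nu))}$, and $N$ acts on $V_p$.

\begin{defn}
The \emph{de Rham cohomology} of $\Delta$ is
\begin{align}
H_p=V_p\Big/\sum_{\nu\in N}(\tau_\nu-1)V_p .
\end{align}
Exchanging $p$ and $q$, we obtain sheaves $\cL'_l$ on $X_q$ and spaces $V_q$, $H_q$. The group $W$ acts on $H_p$ and $H_q$ by substitution.
\end{defn}

Let $f$ and $g$ be sections of $\cL_l$ and $\cL'_{l'}$. By \eqref{orders}, $fg\Delta$ is a holomorphic multiple of a product whose $\mu$-th factor has order
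\begin{align}\label{prodorder}
[j<l_\mu]+[k<l'_\mu]-1\qquad\text{along }D_\mu^{j,k}.
\end{align}
Its poles therefore lie on the $D_\mu^{j,k}$ with $j\ge l_\mu$ and $k\ge l'_\mu$. For non-resonant $a$ we can thus define
\begin{align}\label{pair}
\langle f,g\rangle=\oint fg\Delta .
\end{align}
Since $(\tau_\nu f)g\Delta=(fg\Delta)(q^\nu z)$, and similarly for $g$, this is a $W$-invariant pairing $H_p\times H_q\to\C$.

\section{The cohomology and its pairing}\label{seccoh}

We use proper base change and the projection formula for sheaves on locally compact spaces \cite[Chapter II]{KS}.

\subsection{Finiteness}

\begin{thm}\label{finite}
The space $H_p$ is finite dimensional for every balanced $a$.
\end{thm}

We first construct a sheaf that computes $H_p$. Put
\begin{align}\label{Y}
\widetilde\cX=\{(z,\sigma,\sigma')\in T\times\NR\times\NR\mid\log|z|+\sigma\log|q|+\sigma'\log|p|=0\}.
\end{align}
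Both $(z,\sigma)$ and $(z,\sigma')$ are coordinates on $\widetilde\cX$. The group $N\times N$ acts by
\[
(z,\sigma,\sigma')\mapsto(q^\nu p^{\nu'}z,\ \sigma-\nu,\ \sigma'-\nu').
\]
The quotient $\cX$ is a compact torus of dimension $3n$. The coordinates $\sigma$ and $\sigma'$ define fibrations $\pi,\pi':\cX\to\NR/N$, with fibers $X_p$ and $X_q$ respectively. We also have $\cX=(X_p\times\NR)/N$.

Fix $s\in\R^\Sigma$ and put $l_\mu(\sigma)=\lfloor\mu(\sigma)-s_\mu\rfloor$. Let $\cF$ be the sheaf on $X_p\times\NR$ whose sections are meromorphic in $z$ and locally independent of $\sigma$, with stalks
\begin{align}
\cF_{(z,\sigma)}=\cL_{l(\sigma),z}.
\end{align}
These stalks define a sheaf because $l$ is upper semicontinuous. Since $l_\mu(\sigma+\nu)=l_\mu(\sigma)+\mu(\nu)$, the operators $\tau_\nu$ make $\cF$ equivariant. We also write $\cF$ for the resulting sheaf on $\cX$.

Let $\cE^\bullet$ be the complex of smooth forms modulo the ideal generated by $dz_1,\ldots,dz_n$. By the Poincar\'e and Dolbeault lemmas, it resolves the sheaf $\cO$ of functions that are holomorphic in $z$ and locally independent of $\sigma$. The stalks of $\cF$ are free of rank one over $\cO$. So $\cF\otimes_\cO\cE^\bullet$ is a fine resolution of $\cF$.

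For $z\in X_p$ consider the open convex set
\begin{align}
U_z=\{\sigma\mid\mu(\sigma)-s_\mu<j_\mu+1\text{ for all }\mu\text{ active at }z\}.
\end{align}

\begin{prop}\label{compare}
Suppose that every $U_z$ is non-empty. Then, for all $i\in\Z$,
\begin{align}
H^{n-i}(\cX,\cF)\cong H_i(N,V_p),
\end{align}
where the right-hand side is group homology. In particular $H^n(\cX,\cF)\cong H_p$.

The class of $f\in V_p$ is obtained as follows. Take a closed, compactly supported section of $\cF\otimes\cE^n$ on $X_p\times\NR$ whose integral along $\NR$ is $f$, and sum its translates by $N$.
\end{prop}

\begin{proof}
Let $\rho:X_p\times\NR\to X_p$ be the projection. We claim that the inclusion $\cF\subset\rho^{-1}\cV$ induces an isomorphism
\begin{align}\label{local}
R\rho_!\cF\cong R\rho_!\rho^{-1}\cV=\cV[-n].
\end{align}
By base change we may fix $z$. Let $B$ be the polynomial ring in indeterminates $y_\mu$, one for each active $\mu$. Let $\mathcal U$ be the subsheaf of the constant sheaf $B$ on $\NR$ whose stalk at $\sigma$ is the ideal generated by $\prod_{l_\mu(\sigma)>j_\mu}y_\mu$.

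For a monomial $m\in B$, the set of $\sigma$ with $m\in\mathcal U_\sigma$ is
\[
U(m)=\{\sigma\mid\mu(\sigma)-s_\mu<j_\mu+1\text{ for all active }\mu\text{ with }y_\mu\nmid m\}.
\]
It is open and convex, and it contains $U_z$. So $H_c^*(U(m),\C)\to H_c^*(\NR,\C)$ is an isomorphism. Since $\mathcal U=\bigoplus_m\C_{U(m)}\,m$, the map $R\Gamma_c(\NR,\mathcal U)\to R\Gamma_c(\NR,B)$ is an isomorphism.

Let $y_\mu$ act on $\cV_z$ as $x_\mu$. By \eqref{stalk}, the restriction of $\cF$ to $\{z\}\times\NR$ is $\mathcal U\otimes_B\cV_z$. The stalks of $\mathcal U$ are free over $B$, so the projection formula gives \eqref{local}.

Now put $K^\bullet=\Gamma_c(X_p\times\NR,\cF\otimes\cE^\bullet)$. By \eqref{local}, its cohomology is $V_p$ in degree $n$ and zero elsewhere. The isomorphism is given by integration along $\NR$.

Choose $\psi\in C_c^\infty(\NR)$ whose translates by $N$ sum to $1$. The map $\omega\mapsto\sum_\nu\nu\otimes\psi\cdot(\nu^{-1}\omega)$ splits the surjection $\C[N]\otimes_\C K^i\to K^i$. So each $K^i$ is a projective $\C[N]$-module. Summation over $N$ identifies the coinvariants of $K^\bullet$ with $\Gamma(\cX,\cF\otimes\cE^\bullet)$. The assertions follow.
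\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By the Farkas lemma, $U_z$ is non-empty if $\sum_{\mu\in C}n_\mu(j_\mu+1+s_\mu)>0$ for every positive circuit $C$ of weights active at $z$. By \eqref{circ}, the integer $\sum n_\mu j_\mu$ is determined by $a_C$. There are finitely many circuits. Hence, if all $s_\mu$ are large, every $U_z$ is non-empty and Proposition \ref{compare} applies.

The hyperplanes $\mu(\sigma)-s_\mu\in\Z$ cut $\NR$ into bounded cells, finitely many modulo $N$. On a cell $c$ the vector $l(\sigma)$ has a constant value $l(c)$. We have $\pi^{-1}(c)=X_p\times c$ and
\begin{align}\label{cell}
H_c^i(\pi^{-1}(c),\cF)=H^{i-\dim c}(X_p,\cL_{l(c)}).
\end{align}
These spaces are finite dimensional. The exact sequences of the filtration by cells show that $H^*(\cX,\cF)$ is finite dimensional.
\end{proof}

For non-resonant $a$ the active weights lie in an open half-space, so Proposition \ref{compare} applies to \emph{every} $s$.

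\subsection{Perfectness of the pairing}

\begin{thm}\label{perfect}
Suppose that $a$ is non-resonant. Then $H_i(N,V_p)=0$ for $i>0$, and the pairing \eqref{pair} is perfect on $H_p\times H_q$ and on $H_p^W\times H_q^W$.
\end{thm}

The proof uses the second fibration. Define $s'_\mu$ and $l'_\mu(\sigma')$ by
\begin{align}
(s_\mu+1)\log|q|+s'_\mu\log|p|=\log|a_\mu|,\qquad l'_\mu(\sigma')=\lceil\mu(\sigma')-s'_\mu\rceil .
\end{align}

\begin{lemm}\label{dual}
Multiplication by $\Delta$ identifies the restriction of $\cF$ to the fiber $\pi'^{-1}(\sigma')=X_q$ with $(\cL'_{l'(\sigma')})^{-1}$.
\end{lemm}

\begin{proof}
Let $(z,\sigma,\sigma')\in\widetilde\cX$ with $z\in D_\mu^{j,k}$. Applying $\mu$ to the equation in \eqref{Y} gives
\[
(\mu(\sigma)-s_\mu-j-1)\log|q|+(\mu(\sigma')-s'_\mu-k)\log|p|=0 .
\]
Both logarithms are negative. Therefore
\begin{align}\label{switch}
j<l_\mu(\sigma)\iff\mu(\sigma)-s_\mu\ge j+1\iff\mu(\sigma')-s'_\mu\le k\iff k\ge l'_\mu(\sigma').
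\end{align}
So the order \eqref{prodorder} is zero for every active $\mu$. This says that $\Delta\,\cF_{(z,\sigma)}\,\cL'_{l'(\sigma'),z}=\cO_z$. Finally, multiplication by $\Delta$ turns $\tau_\nu$ into the substitution $z\mapsto q^\nu z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perfect}]
Take all $s_\mu$ very negative, so that all $s'_\mu$ are large. Since $\sum_\mu\mu(\sigma')\mu^2=0$, we have
\[
Q_{l'(\sigma')}=\sum_{\alpha>0}\alpha^2+\sum_{\mu\in\Sigma}\bigl(\mu(\sigma')-l'_\mu(\sigma')\bigr)\mu^2 .
\]
Each coefficient in the second sum exceeds $s'_\mu-1$, so this form is positive definite for every $\sigma'$. Lemma \ref{dual} and proper base change give $R^i\pi'_*\cF=0$ for $i\ne n$.

Hence $H^i(\cX,\cF)=0$ for $i<n$, which proves the first assertion. Moreover, $H^n(\cX,\cF)$ is the space of global sections of $R^n\pi'_*\cF$. So a class in $H^n(\cX,\cF)$ is zero if its restriction to every fiber of $\pi'$ is zero.

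We now represent the class of $f\in V_p$ by a form. Let $f$ be a section of $\cL_l$. Put
\[
\Omega=\{(z,\sigma)\mid\mu(\sigma)-s_\mu<j_\mu+1\text{ for all }\mu\text{ active at }z\text{ with }j_\mu\ge l_\mu\}\subset X_p\times\NR .
\]
Its complement is a locally finite union of closed sets, so $\Omega$ is open. Its fibers over $X_p$ are convex and contain $U_z$. By \eqref{stalk}, $f$ is a section of $\cF$ on $\Omega$.

A partition of unity gives a smooth map $\phi:X_p\to\NR$ with graph in $\Omega$. By compactness there is a closed ball $O$ about $0$ such that $(z,\phi(z)+O)\subset\Omega$ for all $z$. Let $\beta$ be an $n$-form of integral $1$ supported in $O$. By Proposition \ref{compare}, the class of $f$ is represented by the sum of the translates of
\[
\omega_f=f(z)\cdot(\sigma-\phi(z))^*\beta .
\]

Fix $\sigma'$ and let $g\in H^0(X_q,\cL'_{l'(\sigma')})$. On the fiber over $\sigma'$, the coordinate $\sigma=\sigma(z)$ is determined by \eqref{Y}. We pair the restricted class with $g$ by Serre duality on $X_q$ and unfold the sum over $N$. The result is
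\begin{align}\label{serre}
\int_T fg\Delta\,\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_n}{z_n}\wedge(\sigma(z)-\phi(z))^*\beta .
\end{align}
Put $v(z)=-\phi(z)\log|q|-\sigma'\log|p|$. This map is bounded, and
\[
\log|z|-v(z)=-\log|q|\cdot(\sigma(z)-\phi(z)).
\]
The poles of $fg\Delta$ lie on the $D_\mu^{j,k}$ with $j\ge l_\mu$ and $k\ge l'_\mu(\sigma')$. At a point of such a divisor, \eqref{switch} and the choice of $O$ give
\[
\mu(\sigma(z))\ge s_\mu+j+1>\mu(\phi(z)+w)\qquad(w\in O).
\]
So $v$ is admissible, and $\sigma(z)-\phi(z)\notin O$ on the poles. Hence \eqref{serre} equals $\langle f,g\rangle$ up to a non-zero constant.

Suppose now that $\langle f,g\rangle=0$ for all $g\in V_q$. By Serre duality, the class of $f$ restricts to zero on every fiber of $\pi'$, so it is zero. Thus $H_p\to H_q^*$ is injective. By symmetry $H_q\to H_p^*$ is injective too. Both spaces are finite dimensional, so the pairing is perfect. Since it is $W$-invariant, it is also perfect on the invariants.
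\end{proof}

\subsection{The dimension}

For the invariant part we take $s=0$. Choose a cell decomposition of $\NR$ which is invariant under $W\ltimes N$ and refines the arrangement $\mu(\sigma)\in\Z$. We require that the stabilizer $W_c$ of each cell $c$ fix $c$ pointwise. For $G$ simply connected and semisimple, it suffices to add the hyperplanes $\alpha(\sigma)\in\Z$. The orbits of cells are then represented by the cells in the closed alcove.

The finite group $W_c$ acts on $\cL_{l(c)}$ by the operators $\tau_\nu w$. Let $\chi_c$ be the multiplicity of the character $\tau_\nu w\mapsto\sgn(w)$ in $\sum_i(-1)^iH^i(X_p,\cL_{l(c)})$.

\begin{thm}\label{rank}
Suppose that $a$ is non-resonant.
\begin{itemize}
\item[(1)] Let $\eta\in\NR^*$ be generic. Then $\dim H_p=\sum_J|\det J|^3$, summed over the bases $J\subset\Sigma$ of $\NR^*$ such that $\eta\in\sum_{\mu\in J}\R_{>0}\,\mu$. The determinants are taken in a basis of $N$.
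\item[(2)] We have
\begin{align}\label{rankW}
\dim H_p^W=\sum_{c}(-1)^{n-\dim c}\chi_c ,
\end{align}
summed over the cells modulo $W\ltimes N$.
\end{itemize}
\end{thm}

\begin{proof}
By Proposition \ref{compare} and Theorem \ref{perfect}, for every $s$ the sheaf $\cF$ has cohomology only in degree $n$.

(2) Take $s=0$, so that $\cF$ is $W$-equivariant. Integration along $\NR$ twists the action of $W$ by the sign character. So $H_p^W$ is the sign isotypic part of $H^n(\cX,\cF)$. Taking the equivariant Euler characteristic with \eqref{cell} gives \eqref{rankW}.

(1) Take $s$ generic. Then exactly $n$ hyperplanes pass through each vertex, and their weights form a basis $J$. Modulo $N$ there are $|\det J|$ vertices of type $J$. By \eqref{cell},
\[
(-1)^n\dim H_p=\sum_{c\bmod N}(-1)^{\dim c}\det Q_{l(c)} .
\]
We group the cells according to the vertex $u$ of their closure at which $\eta$ is largest. Let $u$ have type $J$, and write $\eta=\sum_{\mu\in J}\eta_\mu\mu$. A cell in the group of $u$ is specified by choosing, for each $\mu\in J$, either $\mu(\sigma-u)=0$ or $\eta_\mu\,\mu(\sigma-u)<0$.

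If some $\eta_\mu<0$, the two choices for this $\mu$ give the same $l$ and opposite signs. So the group contributes zero. If all $\eta_\mu>0$, the second choice lowers $l_\mu$ by one, and the contribution is
\[
\sum_{J'\subset J}(-1)^{|J'|}\det\Bigl(Q_{l(u)}+\sum_{\mu\in J'}\mu^2\Bigr)=(-1)^n(\det J)^2 .
\]
The equality holds because $\det(Q+\sum_{\mu\in J}t_\mu\mu^2)$ has degree one in each $t_\mu$, and its coefficient of $\prod_\mu t_\mu$ is $(\det J)^2$. Summing over the vertices proves (1).
\end{proof}

\section{The $q$-difference systems}\label{secsys}

Let $A$ be a coset of a subtorus of $(\C^\times)^\Sigma$ consisting of balanced parameters, with $a_{w\mu}=a_\mu$. Let $\Lambda\subset\Z^\Sigma$ be the cocharacter lattice of the subtorus, and write $q^\gamma a=(q^{\gamma_\mu}a_\mu)$ for $\gamma\in\Lambda$. Functions on $A$ are $p$-elliptic if they are meromorphic and invariant under $p^\Lambda$.

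We call $A$ a \emph{balanced family} if $\Delta(q^\nu z)/\Delta(z)$ is also $p$-elliptic in $a$, and $\Delta(p^\nu z)/\Delta(z)$ is also $q$-elliptic in $a$. For semisimple $G$ this is automatic. It follows from \eqref{cross}, because \eqref{bal} gives $\sum_\mu\gamma_\mu\mu^2=0$ and every $W$-orbit of weights has sum zero.

A \emph{$p$-theta quotient} is a non-zero meromorphic function $\varphi$ on $A$ such that each $\varphi(p^\gamma a)/\varphi(a)$ is a constant times a monomial. Put
\begin{align}
c_\gamma(z;a)=\frac{\Delta(z;q^\gamma a)}{\Delta(z;a)}=\prod_{\mu\in\Sigma}\theta_p(a_\mu z^\mu)_{\gamma_\mu},\qquad e_\gamma(a)=c_\gamma(z_0;a),
\end{align}
where $z_0$ is a fixed general point. Then $e_\gamma$ is a $p$-theta quotient.

For a balanced family, $c_\gamma/e_\gamma$ is $p$-elliptic in both $z$ and $a$. Indeed, ellipticity of $c_\gamma$ in $z$ is the same cross-ratio condition as $q$-ellipticity of $\Delta(p^\nu z)/\Delta(z)$ in $a$. By \eqref{cross} this condition forces $\sum_\mu\gamma_\mu\gamma'_\mu\mu=0$ for all $\gamma,\gamma'\in\Lambda$. So the multiplier of $c_\gamma$ under $a\mapsto p^{\gamma'}a$ does not involve $z$.

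Let $K_p$ be the field of $p$-elliptic functions on $A$. The sheaves $\cL_l$ and the operators $\tau_\nu$ are algebraic and defined over $K_p$. They give a $K_p$-space $V_{p,A}$ of functions elliptic in $(z,a)$, and its quotient $H_{p,A}$.

All these objects descend to a countable subfield of $K_p$, and evaluation at a very general point $a$ embeds this subfield in $\C$. Sections, coinvariants and $W$-invariants commute with extension of the field. Hence, by Theorem \ref{finite},
\begin{align}
r:=\dim_{K_p}H_{p,A}^W=\dim_\C H_p(a)^W<\infty\qquad\text{for very general }a\in A .
\end{align}

\subsection{Creative telescoping}

\begin{thm}\label{wz}
Let $A$ be a balanced family and $\nu_1,\ldots,\nu_n$ a basis of $N$. For any $\gamma_0,\ldots,\gamma_r\in\Lambda$ there are $P_0,\ldots,P_r\in K_p$, not all zero, and $h_1,\ldots,h_n\in V_{p,A}$ such that
\begin{align}\label{tel}
\sum_{i=0}^r\frac{P_i(a)}{e_{\gamma_i}(a)}\,\Delta(z;q^{\gamma_i}a)
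=\sum_{j=1}^n\bigl\{(h_j\Delta)(q^{\nu_j}z;a)-(h_j\Delta)(z;a)\bigr\}.
\end{align}
If no $a_C$ is constant on $A$ with value in $q^\Z p^{\Z_{\le0}}$, then
\begin{align}\label{rec}
\sum_{i=0}^r\frac{P_i(a)}{e_{\gamma_i}(a)}\,I(q^{\gamma_i}a)=0 .
\end{align}
\end{thm}

\begin{proof}
The functions $c_{\gamma_i}/e_{\gamma_i}$ are $W$-invariant elements of $V_{p,A}$. There are $r+1$ of them, so their classes are linearly dependent over $K_p$. Multiplying the relation by $\Delta$ gives \eqref{tel}.

Apply \eqref{prodorder} with $g=1$ and $l'=0$. All terms of \eqref{tel} have poles only on divisors $D_\mu^{j,k}$ with $k\ge0$ and $j$ bounded below. By \eqref{circ} and the hypothesis, these are unpinched for very general $a$. Applying $\oint$ gives \eqref{rec}.
\end{proof}

\begin{rem}
Non-resonance is not assumed here. For example, the theorem applies when $\Sigma$ consists of three copies of the roots, with parameters $t_1t_2t_3=pq$.

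After division by $\Delta$, \eqref{tel} is an identity of elliptic functions. As in \cite{WZ}, it can also be summed over a region of a lattice $q^Nz$ on which it has no poles. This gives a recurrence, up to boundary terms, for the corresponding multiple elliptic hypergeometric series.
\end{rem}

\subsection{Fundamental solution and determinant}

Suppose now that a very general point of $A$ is non-resonant. Choose $W$-invariant functions $f_1,\ldots,f_r\in V_{p,A}$ giving a basis of $H_{p,A}^W$. Choose $g_1,\ldots,g_r$ in the same way with $p$ and $q$ exchanged; the two dimensions agree by Theorem \ref{perfect}. Put
\begin{align}
Y(a)=\Bigl(\oint f_ig_j\Delta\Bigr)_{1\le i,j\le r}.
\end{align}

\begin{thm}\label{system}
\begin{itemize}
\item[(1)] The matrix $Y$ is meromorphic on $A$, and $\det Y\not\equiv0$. There are matrices $B_\gamma\in GL_r(K_p)$ such that
\begin{align}\label{pfaff}
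Y(q^\gamma a)=e_\gamma(a)B_\gamma(a)Y(a)\qquad(\gamma\in\Lambda).
\end{align}
Every meromorphic vector solution of \eqref{pfaff} is a combination of the columns of $Y$ with $q$-elliptic coefficients. The same holds for the transpose of $Y$, with $p$ and $q$ exchanged.
\item[(2)] Suppose that $\C^\times/p^\Z$ has no complex multiplication. Then
\begin{align}\label{det}
\det Y=\varphi_p(a)\,\varphi_q(a)\prod_{i=1}^{L}\Gamma(\kappa_ia^{d_i})^{m_i}
\end{align}
for a $p$-theta quotient $\varphi_p$, a $q$-theta quotient $\varphi_q$, constants $\kappa_i$, monomials $a^{d_i}$ and integers $m_i$. Each hypersurface $\kappa_ia^{d_i}=1$ consists of resonant parameters.
\end{itemize}
\end{thm}

In particular, under these hypotheses, $I(a)$ is zero or has a closed form \eqref{det} whenever the number \eqref{rankW} equals $1$.

\begin{proof}
(1) After clearing a denominator depending only on $a$, the function $f_ig_j\Delta$ is a holomorphic function divided by $\prod(1-a_\mu q^jp^kz^\mu)$. The product is over $\mu\in\Sigma$ and over $j,k$ bounded below. By Lemma \ref{contour}, the integral is holomorphic where these poles are unpinched.

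At a given parameter there are only finitely many pinches, by \eqref{circ}. Consider one of them, given by $y_\mu=a_\mu q^{j_\mu}p^{k_\mu}z^\mu=1$ for $\mu\in C$. The function $1-\prod_{\mu\in C}y_\mu^{n_\mu}$ is independent of $z$ and is not identically zero on $A$. It lies in the ideal generated by the $1-y_\mu$. Multiplying by it splits the integrand into terms, each of which lacks one of these poles. After finitely many such steps all terms are unpinched. So $Y$ is meromorphic. Theorem \ref{perfect} at a very general point gives $\det Y\not\equiv0$.

The function $f_i(z;q^\gamma a)c_\gamma(z;a)/e_\gamma(a)$ is a $W$-invariant element of $V_{p,A}$. Let the $i$-th row of $B_\gamma$ be the coordinates of its class in the basis $f_1,\ldots,f_r$. Since $g_j(z;q^\gamma a)=g_j(z;a)$, we obtain \eqref{pfaff}, and $B_\gamma$ is invertible because $Y$ is. If $u$ is another solution, then $Y^{-1}u$ is invariant under $q^\Lambda$.

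(2) We use the Ore--Sato argument, as Loeser and Sabbah \cite{LS} do for ordinary integrals. By \eqref{pfaff}, the ratios $\det Y(q^\gamma a)/\det Y(a)$ are $p$-theta quotients. Their divisors form a $1$-cocycle of $\Lambda$ with values in the divisor group of the abelian variety $\bar A=A/p^\Lambda$. This group is the direct sum of the modules $\Z[\Lambda/\Lambda_Z]$. Here $Z$ runs over representatives of the $q^\Lambda$-orbits of prime divisors, and $\Lambda_Z$ is the stabilizer. Only finitely many orbits occur in the cocycle.

For a sublattice $\Lambda'$, the Zariski closure of $q^{\Lambda'}$ in $\bar A$ has dimension equal to the rank of $\Lambda'$. So $\Lambda/\Lambda_Z$ is infinite, and inflation gives
\[
H^1(\Lambda,\Z[\Lambda/\Lambda_Z])=H^1(\Lambda/\Lambda_Z,\Z[\Lambda/\Lambda_Z]).
\]
This group vanishes unless $\Lambda/\Lambda_Z$ has rank one. In that case $Z$ is a fiber $\kappa a^d\in p^\Z$ of a primitive character $d$. The group is then $\Z$, generated by the cocycle of $\Gamma(\kappa a^d)$.

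So we can divide $\det Y$ by finitely many powers of such gamma functions, one for each orbit, and make the cocycle the coboundary of a divisor on $\bar A$. Without complex multiplication, every line bundle on $\bar A$ has monomial factors of automorphy on $A$. So this divisor is the divisor of a $p$-theta quotient $\varphi_p$. Divide by $\varphi_p$ as well, and call the result $\varphi_q$. The ratios $\varphi_q(q^\gamma a)/\varphi_q(a)$ are $p$-theta quotients without zeros or poles, hence constants times monomials. This proves \eqref{det}.

Finally, suppose that $\kappa_ia^{d_i}=1$ contains a non-resonant point. Then so does each hypersurface $Z_{j,k}=\{\kappa_iq^jp^ka^{d_i}=1\}$. If $|j|$ and $|k|$ are both large, then $\varphi_p$ and $\varphi_q$ have order zero along $Z_{j,k}$, and the $f$'s and $g$'s are regular there. So $\det Y$ has no pole along $Z_{j,k}$. But by \eqref{orders} its order is $-m_i$ for $j,k\gg0$ and $m_i$ for $j,k\ll0$. Hence $m_i=0$, and this factor can be omitted.
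\end{proof}

\section{Examples}\label{secex}

\subsection{$SL_2$ and the Riemann--Papperitz integral}\label{secSL2}

Let $M\ge0$, and take
\begin{align}
\Delta=\frac{\prod_{i=1}^{2M+6}\Gamma(u_iz)\Gamma(u_i/z)}{\Gamma(z^2)\Gamma(z^{-2})},\qquad u_1\cdots u_{2M+6}=(pq)^{M+1},
\end{align}
with non-resonant $u_i$. The alcove is $[0,\frac12]$, and it has three cells.
\begin{itemize}
\item On the open edge the sheaf has degree $2M+10$, so $\chi_c=2M+10$.
\item At $0$ we count the $p$-elliptic functions with $f(1/z)=-f(z)$ and at most simple poles at the four points of order dividing $2$. So $\chi_c=3$.
\item At $\frac12$ put $x=q^{1/2}z$ and write
\[
f\Delta=h(x)\,x^{-1}\theta_q(x^2)\prod_i\Gamma(u_iz)\Gamma(u_i/(qz)).
\]
We count the holomorphic $h$ with $h(px)=(px^2)^{-M-5}h(x)$ and $h(1/x)=h(x)$. So $\chi_c=M+6$.
\end{itemize}
Formula \eqref{rankW} gives $r=(2M+10)-3-(M+6)=M+1$, in agreement with \cite{RS}.

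This is also the rank of Nobukawa's system, and the two integrands are related as follows. Put $u_k=p^{-1/4}b_k$ and $u_{M+3+k}=qp^{1/4}/a_k$ for $1\le k\le M+3$. Then multiply $M+1$ of the $u_i$ by $p$, and put $z=p^{1/4}t$. The balancing condition becomes the condition in \eqref{RP}, and
\[
\frac{\Delta(qz)}{\Delta(z)}\longrightarrow q\prod_{k=1}^{M+3}\frac{1-b_kt}{1-a_kt}\qquad(p\to0).
\]
The limit is the ratio of consecutive terms of the Jackson integral \eqref{RP}.

\subsection{$G_2$}

Let $\Sigma$ consist of $m\ge5$ copies of the short roots of $G_2$, with parameters $u_1,\ldots,u_m$. The balancing condition is $(u_1\cdots u_m)^2=(pq)^{m-4}$. The monomials $a_C$ have degree $2$ or $3$, so a very general parameter is non-resonant.

\begin{prop}
For odd $m$ the system has rank $r=(m-3)^2/4$.
\end{prop}

For $m=5$ the rank is one, as expected from the evaluation in \cite{IN2}.

\begin{proof}
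Write $N=\{\nu\in\Z^3\mid\nu_1+\nu_2+\nu_3=0\}$, with short roots $\pm\epsilon_i$. Put $E=\epsilon_1^2+\epsilon_2^2+\epsilon_3^2$ and $L=m+4$. The alcove has vertices
\[
0,\qquad v_2=(\tfrac12,0,-\tfrac12),\qquad v_3=(\tfrac23,-\tfrac13,-\tfrac13),
\]
and its faces are the cells. By \eqref{Ql}, the form $Q_{l(c)}$ is $4E$ at $0$. On the edge $0v_2$ and at $v_2$ it is $4E+m(\epsilon_1^2+\epsilon_3^2)$, of determinant $L(L+8)$. Elsewhere it is $LE$, of determinant $3L^2$. All these forms are positive definite.

At $0$ we count the $W$-invariant theta functions of level $4$. By Looijenga's theorem \cite{Lo}, their number is the number of solutions of $k_0+k_1+2k_2=4$ in non-negative integers, which is $9$.

For the other cells we use the holomorphic Lefschetz formula, for the action twisted by $\sgn$. Each reflection in $W_c$ fixes a connected elliptic curve in $X_p$. It preserves $\prod_\mu\Gamma(a_\mu q^{l_\mu(c)}z^\mu)$, and $\delta_q$ vanishes simply on its mirror in $T$. So its twisted action on the fibers over this curve is trivial, and its trace is half the degree of the sheaf on the curve. For the form $LE$, a long root gives the trace $3L$. For the other form, the short root gives $L$ and the long root gives $L+8$.

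At $v_3$, a rotation of order $3$ has nine fixed points, all lying on the mirrors. So its trace is $3$. At $v_2$, the rotation of order $2$ has trace $\pm1$, because $L(L+8)$ is odd \cite[Section 4.6]{BL}. Integrality of $\chi_c$ forces the value $+1$. We obtain
\[
\begin{array}{c|cccccc}
c&\text{interior}&0v_3,\ v_2v_3&0v_2&0&v_2&v_3\\\hline
\chi_c&3L^2&\frac{3L(L+1)}2&\frac{L(L+9)}2&9&\frac{(L+1)(L+9)}4&\frac{(L+1)(L+2)}2
\end{array}
\]
The alternating sum \eqref{rankW} is $(L-7)^2/4=(m-3)^2/4$.
\end{proof}

\section{Summary and discussions}\label{secsum}

For every balanced integrand \eqref{int}, the de Rham cohomology is finite dimensional (Theorem \ref{finite}), and difference equations exist in every balanced family (Theorem \ref{wz}). Away from resonance, the rank is given by Theorem \ref{rank}, and the integrals form a complete set of solutions (Theorems \ref{perfect} and \ref{system}). The following problems remain.

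\begin{itemize}
\item[(1)] In some families the balancing condition forces resonance. There we have proved finiteness and the existence of equations, but neither a rank formula nor completeness.
\item[(2)] We have not determined the exponents $m_i$ or the theta quotients in \eqref{det}. We also have not decided when the system is irreducible, so the single function $I(a)$ may satisfy a system of smaller rank.
\item[(3)] The torus $\cX$ has a fibration for every primitive vector of $\Z^3$, and we used two of them. Comparing three should give a matrix version of the three-term relation of Felder and Varchenko \cite{FV} for the elliptic gamma function.
\item[(4)] The limit in section \ref{secSL2} suggests a Jackson integral of Riemann--Papperitz type for any group. It would be useful to know when the rank is preserved in this limit, as it is for \eqref{RP}.
\end{itemize}

\end{document}
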